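\documentclass[12pt,a4paper]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\vi}{\vskip 0.1in \noindent}

\begin{document}
\title{Bounded hyperfiniteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

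\begin{abstract}
A uniformly amenable graph can be cut into bounded pieces by a random separator
that rarely contains any given vertex. A natural route to the conjecture that
amenable Borel equivalence relations are hyperfinite is to replace this random
separator by arbitrarily many deterministic ones that overlap boundedly. We
prove that this is impossible in general. We construct a finitely generated
solvable group such that, among any $N$ separators of its Cayley graph, at least
$N^{1/2-o(1)}$ have a common vertex, whatever the bound on the size of the pieces.
The group does not coarsely embed into any median graph, nor into the integer
lattice of Hilbert space. Hence Property~A, and even amenability, does not imply
coarse embeddability into a space with walls. The dimension growth of the group
is at least $r^{2-o(1)}$. We also obtain graphs of growth $\exp(O(r^\gamma))$,
for every $\gamma>2/3$, with no boundedly overlapping separators and no such
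embedding. The hyperfiniteness conjecture itself is not decided here.
\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
\noindent
We begin with the problem in Borel combinatorics from which our question arises
(see \cite{KM} for background). A countable Borel equivalence relation is
\textbf{hyperfinite} if it is an increasing union of Borel equivalence relations
with finite classes. It is \textbf{amenable} if there are Borel assignments
$x\mapsto p_n(x)$ of probability measures on the class of $x$ such that
$\|p_n(x)-p_n(y)\|_1\to 0$ for all equivalent $x$ and $y$.

\begin{conjecture}[see \cite{KM}]\label{conj}
Amenable countable Borel equivalence relations are hyperfinite.
\end{conjecture}
\noindent
For orbit relations of amenable groups this is a question of Weiss \cite{Weiss}.
Connes, Feldman and Weiss \cite{CFW} proved the conjecture modulo null sets.
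\vi
Next we turn to the uniform theory. Let $G$ be a graph of bounded vertex degrees.
A set $Y$ of vertices is a \textbf{$K$-separator} if every component of
$G\setminus Y$ has at most $K$ vertices. It is a \textbf{separator} if it is a
$K$-separator for some $K$. The graph has \textbf{Property A} \cite{Yu} if for
every $\eps>0$ there are $R\geq1$ and probability measures $p(x)$ such that
\begin{itemize}
\item $p(x)$ is supported in the ball of radius $R$ around $x$,
\item $\|p(x)-p(y)\|_1\leq\eps$ whenever $x$ and $y$ are adjacent.
\end{itemize}
A Borel graph is \textbf{uniformly amenable} if the measures can be chosen in a
Borel way. A measured graph is \textbf{uniformly hyperfinite} if for every
$\eps>0$ there is a $K$ such that every induced subgraph of positive measure has
a $K$-separator of relative measure less than $\eps$. Elek \cite{Elek} proved
that the two notions agree almost everywhere for measured graphs of \emph{bounded
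type}, that is, with bounded degrees and with bounded Radon--Nikodym derivatives
along the edges. His proof passes through fractional versions of separators. Elek
and Tim\'ar then removed the measure.

\begin{theorem}[{\cite[Section 2]{ET}}]\label{ETtheorem}
Let $\cG$ be a uniformly amenable Borel graph and let $\eps>0$. Then for some $N$
there are Borel separators $Y_1,\dots,Y_N$ such that each vertex lies in at most
$\eps N$ of them.
\end{theorem}
\noindent
For hyperfiniteness one would like an infinite sequence of separators in which
each vertex occurs only finitely often (Lemma \ref{pointfinite}). The uniform
version of this requirement is the subject of our paper.

\begin{definition}
Let $G$ be a graph of bounded vertex degrees. Let $m_G(N)$ be the least integer
$m$ for which there are separators $Y_1,\dots,Y_N$ such that each vertex lies in
at most $m$ of them. We call $G$ \textbf{boundedly hyperfinite} if
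$\sup_N m_G(N)<\infty$.
\end{definition}
\noindent
The separators need not be measurable, and no particular bound is imposed on the
size of the pieces. The function $m_G$ is subadditive, so Theorem \ref{ETtheorem}
gives $m_G(N)=o(N)$ for graphs with Property A. Does uniform amenability imply
bounded hyperfiniteness?
\vi
The same rounding problem occurs in coarse geometry. A map $F$ from a connected
graph to a metric space is a \textbf{coarse embedding} if it is Lipschitz and for
every $M$ there is an $R$ such that $d(F(v),F(w))\geq M$ whenever $d(v,w)\geq R$.
Graphs with Property A coarsely embed into Hilbert space \cite{Yu} and into
$\ell^1$. The discrete counterpart of $\ell^1$ is the \textbf{Hamming cube}
$\Ham(J)$, the family of finite subsets of a set $J$ with the metric
$|A\triangle B|$. We regard it as the set of $0$--$1$ vectors in $\ell^1(J)$. A
coordinate of a map into $\Ham(J)$ is a \textbf{wall}, and the distance between
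two images is the number of walls between them. The \textbf{median graphs} are
the $1$-skeleta of CAT(0) cube complexes, of finite or infinite dimension, and
each of them embeds isometrically into a Hamming cube \cite{Chepoi}. Does
Property A imply coarse embeddability into a median graph?
\vi
Finally, let $D_G(r)$ be the least $m$ such that $G$ is covered by $m$ families
of uniformly bounded sets, where distinct members of the same family are at
distance more than $r$. Up to an additive constant, this is Gromov's
\textbf{dimension growth} function (see \cite{DS}).
\vi
Our main result answers both questions in the negative, already for solvable
groups.

\begin{theorem}\label{main}
There are a finitely generated solvable group $\Gamma$, of derived length at most
five, and a constant $c>0$ such that the Cayley graph $G$ of $\Gamma$ has the
following properties.
\begin{enumerate}
\item $G$ does not coarsely embed into any median graph, nor into the integer
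lattice of $\ell^p$ for any $1\leq p<\infty$.
\item $m_G(N)\geq c\sqrt N/(\log N)^{3/2}$ for all $N\geq2$. In particular, $G$
is not boundedly hyperfinite.
\item $D_G(r)\geq c\,r^2/(\log r)^5$ for all $r\geq2$.
\end{enumerate}
\end{theorem}
\noindent
Derived length four suffices for (1) and for the failure of bounded
hyperfiniteness. Exponential growth is not needed for these two conclusions
either.

\begin{theorem}\label{growth}
For every $\gamma>2/3$ there is a connected graph $G$ of maximum degree six whose
balls of radius $r$ have $\exp(O(r^\gamma))$ vertices, such that
\begin{itemize}
\item $G$ does not coarsely embed into any median graph,
\item $m_G(N)\geq N^{\eta}$ for some $\eta>0$ and all large $N$.
\end{itemize}
\end{theorem}
\noindent
We stress that Conjecture \ref{conj} and Weiss's question remain open. Our
theorems refute their bounded version. They show that a proof for all solvable
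groups, or for all Borel graphs of subexponential growth, cannot consist in
producing separators with a uniform bound on their overlaps.
\vi
Section \ref{further} discusses earlier work and the idea of the construction.
The proof is a chain of three implications about one family of graphs, given in
Sections \ref{steps}, \ref{concentration} and \ref{walls}. Sections
\ref{subexp} and \ref{solvable} deduce Theorems \ref{growth} and \ref{main}. In
the last section we return to measured graphs and free actions.

\section{Further motivation and examples}\label{further}
\noindent
The following standard observation links separators to Conjecture \ref{conj}.

\begin{lemma}\label{pointfinite}
Let $\cG$ be a Borel graph of bounded vertex degrees. Suppose that
$Y_1,Y_2,\dots$ are Borel separators and that each vertex lies in finitely many
of them. Then the connectedness relation of $\cG$ is hyperfinite.
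\end{lemma}
\begin{proof}
Let $E_n$ be generated by the edges with no endpoint in $\bigcup_{i\geq n}Y_i$.
These Borel relations are finite and increasing, and every edge belongs to one of
them.
\end{proof}
\noindent
Sequences of this kind come from the orthogonal marker regions of Gao and Jackson
\cite{GJ}, where a dimension bound limits the number of boundaries that pass near
a point. The method was extended to finite Borel asymptotic dimension in
\cite{CJMST}, and through that to graphs of polynomial growth in \cite{BY}.
Greb\'ik, Marks, Rozho\v n and Shinko \cite{GMRS} used it to prove hyperfiniteness
for growth $\exp(O(r^\gamma))$ with $\gamma\approx0.1523$. They report an
improvement to $\gamma\approx 0.1716$ by Jing Yu, and they determine the limit of
their particular argument. They also point to the cases of all $\gamma<1$ and of
sublinear dimension growth as natural next goals. Theorem \ref{growth} is an
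obstruction that does not depend on how the separators are built. Theorem
\ref{main}(3) shows that even linear dimension growth does not cover all solvable
groups.
\vi
On the geometric side, every amenable group acts properly on a space with
\emph{measured} walls \cite{CMV,CDH}. Distorted cyclic subgroups prevent some
solvable groups from acting properly on a CAT(0) cube complex \cite{Haglund}, but
this obstruction concerns only actions. A graph of bounded degrees and finite
asymptotic dimension coarsely embeds into a finite product of trees \cite{Dra},
hence into a median graph. Even the example of Arzhantseva, Guentner and
\v Spakula \cite{AGS}, which embeds into Hilbert space but lacks Property A, is
embedded by means of discrete walls. We know of no earlier graph of bounded degrees
that coarsely embeds into Hilbert space but into no median graph.
\vi
\textbf{Example 1.} The grid $\Z^d$ is boundedly hyperfinite. For
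$1\leq i\leq N$, let $Y_i$ consist of the points having some coordinate congruent
to $i$ modulo $N$. These are separators, and no point lies in more than $d$ of
them.
\vi
\textbf{Example 2.} Infinite dimension alone does not obstruct an embedding. The
group $\Z\wr\Z$ contains $\Z^d$ for every $d$. Yet it is a subgroup of Thompson's
group $F$, which acts properly on a CAT(0) cube complex \cite{Farley}.
\vi
Let us describe the construction informally. In the grid $\Z^k$ a step crosses
only one coordinate wall. If all diagonal steps $s\in\{-1,1\}^k$ are allowed,
then some step crosses about $k$ walls. In a graph of bounded degrees, however,
it takes about $k$ moves to select a diagonal, and this cancels the gain.

We therefore store the current direction in an expander. Passing from one
direction to another is then cheap \emph{on average}, provided that both are
almost uniformly distributed. A walk with almost uniform directions can be
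confined to a box of side about $\sqrt k$, and can forget its starting point in
about $\sqrt k$ steps. Topology provides a box that is split by $k$ walls at
once. So some step crosses about $\sqrt k$ walls.
\vi
Several ingredients are borrowed. Our basic graph is a replacement product
\cite{RVW}, realized in a semidirect product as in \cite{ALW}. The walk in
Section \ref{concentration} is a discrete version of the rotation argument of
Maurey and Pisier \cite{Pisier}. Lower bounds for dimension growth by the
Lebesgue covering theorem, in the form of the Hex lemma, appear in \cite{DS}. The
exponential weights in Section \ref{walls} go back to Ozawa \cite{Ozawa}. The
embedding in Section \ref{solvable} uses the commutator trick of Neumann and
Neumann \cite{NN}, with control of word lengths in the spirit of Olshanskii and
Osin \cite{OO}.

\section{Expansion implies that almost uniform steps are short}\label{steps}
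\noindent
All logarithms are natural. Fix an integer $k\geq2$ and put
$$S=\{-1,1\}^k,\qquad
\Lambda=\{x\in\Z^k : x_1\equiv x_2\equiv\dots\equiv x_k \bmod 2\}.$$
Thus $\Lambda$ is the subgroup of $\Z^k$ generated by $S$. Let $0<\lambda\leq1$.
A \textbf{$\lambda$-expander} on $S$ is a regular multigraph $B$ with vertex set
$S$ whose random walk has spectral gap at least $\lambda$. This means that every
$g:S\to\R$ satisfies
\begin{equation}\label{gap}
\Var(g)\leq\frac1{2\lambda}\,\E\,(g(s)-g(s'))^2,
\end{equation}
where the variance is taken for the uniform measure and $(s,s')$ is a uniformly
random oriented edge of $B$.

\begin{definition}
Let $B$ be a $\lambda$-expander on $S$. The \textbf{direction graph} $X(k,B)$ has
vertex set $\Lambda\times S$ and two kinds of edges:
\begin{itemize}
\item $(x,s)$ is joined to $(x,s')$ if $s$ and $s'$ are adjacent in $B$,
\item $(x,s)$ is joined to $(x+s,s)$.
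\end{itemize}
We call $x$ the \textbf{position} of the vertex $(x,s)$.
\end{definition}
\noindent
The graph $X(k,B)$ is connected, and the distance between two vertices is at least
the $\ell^\infty$-distance between their positions.
\vi
In this section and the next, $F:X(k,B)\to\ell^1(J)$ is a $K$-Lipschitz map. We
write $\|\cdot\|$ for the $\ell^1$-norm and set
$$a(x)=2^{-k}\sum_{s\in S}F(x,s),\qquad u(x,s)=\|F(x,s)-a(x)\|.$$

\begin{lemma}\label{fibre}
For every $x\in\Lambda$ and for $s$ uniform in $S$,
$$\E\,u(x,s)\leq \frac K\lambda\qquad\text{and}\qquad
\big(\E\,u(x,s)^2\big)^{1/2}\leq\frac{2K}\lambda .$$
\end{lemma}
\begin{proof}
Let $s,t$ be independent and uniform in $S$, and let $(s,s')$ be a uniform
oriented edge. If $g$ takes only the values $0$ and $1$, then
$\E|g(s)-g(t)|=2\Var(g)$. So \eqref{gap} gives
$$\E|g(s)-g(t)|\leq\lambda^{-1}\,\E|g(s)-g(s')|.$$
Integrating over level sets extends this inequality to all real functions $g$.
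Apply it to the coordinates of $F(x,\cdot)$ and sum over $J$. We get
$\E\|F(x,s)-F(x,t)\|\leq K/\lambda$, and the first claim follows by convexity.

The real function $u(x,\cdot)$ is $K$-Lipschitz on $B$. By \eqref{gap} its
variance is at most $K^2/(2\lambda)$. Hence
$\E\,u(x,s)^2\leq K^2/\lambda^2+K^2/(2\lambda)\leq4K^2/\lambda^2$.
\end{proof}
\noindent
Let $(x,\sigma)$ be a random vertex with finitely many possible values. We measure
how far its direction is from uniform by
$$\chi(\sigma\mid x)=\E\Big[\,2^k\sum_{s\in S}\PP(\sigma=s\mid x)^2\Big].$$
This equals $1$ when $\sigma$ is uniform and independent of $x$.

\begin{proposition}\label{short}
If $\chi(\sigma\mid x)\leq e$ and $\chi(\sigma\mid x+\sigma)\leq e$, then
$$\E\,\|a(x+\sigma)-a(x)\|\leq\frac{8K}\lambda .$$
\end{proposition}
\begin{proof}
The function $s\mapsto 2^k\,\PP(\sigma=s\mid x)$ is the conditional density of
$\sigma$ with respect to the uniform measure. By the Cauchy--Schwarz inequality
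and Lemma \ref{fibre},
$$\E\,u(x,\sigma)\leq\chi(\sigma\mid x)^{1/2}\,\frac{2K}{\lambda}
\leq\frac{2\sqrt e\,K}{\lambda}.$$
The same argument bounds $\E\,u(x+\sigma,\sigma)$. The vertices $(x,\sigma)$ and
$(x+\sigma,\sigma)$ are adjacent, so
$$\|a(x+\sigma)-a(x)\|\leq u(x+\sigma,\sigma)+K+u(x,\sigma).$$
Take expectations and use $4\sqrt e+1<8$.
\end{proof}

\section{Short steps imply concentration}\label{concentration}
\noindent
Put $n=\lceil3\sqrt{k\log k}\,\rceil$. Then $n\leq4\sqrt{k\log k}\leq4k$, so
$1+\log n\leq9\log k$. Consequently
\begin{equation}\label{nchoice}
\frac{1+\log n}{n^2}\leq\frac1k .
\end{equation}
Let $\alpha$ be the uniform measure on $\{1,3,\dots,2n-1\}$. We first construct a
walk on the line that forgets its starting point in $2n$ steps. Its direction will
be almost unbiased for an observer who sees only a blurred position.

\begin{lemma}\label{walk}
There is a random sequence $Y_0,\dots,Y_{2n}$ of integers, with increments
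$\xi_t=Y_{t+1}-Y_t\in\{-1,1\}$, that has the following properties.
\begin{itemize}
\item $Y_0$ and $Y_{2n}$ are independent, and both have law $\alpha$.
\item Let $V$ have law $\alpha$ and be independent of the sequence. Then for
$0\leq t<2n$ and $i\in\{t,t+1\}$,
$$\E\Big[\,\E(\xi_t\mid Y_i+V)^2\Big]\leq\frac1k .$$
\end{itemize}
\end{lemma}
\begin{proof}
Let $\nu\in\{0,\dots,2n\}$ take each of the values $0$ and $2n$ with probability
$1/(4n)$, and each other value with probability $1/(2n)$. Then $\E\nu=n$, and
$\nu$ is uniform modulo $2n$. Given $\nu$, choose $(\eta_0,\dots,\eta_{2n-1})$
uniformly among the sign sequences with exactly $\nu$ positive terms. Each
$\eta_t$ is an unbiased sign.

Let $U_0$ be a uniform odd residue modulo $4n$, independent of the signs, and put
$U_{t+1}=U_t+\eta_t$. Even given all the signs, $U_t$ is uniform among the
residues of the parity of $t+1$. So each $U_t$ is independent of the sequence of
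signs. Moreover, $U_{2n}-U_0=2\nu-2n$ is a uniform even residue, so $U_{2n}$ is
independent of $U_0$.

Let $Y_t\in\{0,\dots,2n\}$ be the distance from $U_t$ to $0$ in the cycle
$\Z/4n\Z$. The increments of $Y$ are $\pm1$, and the first property holds.

Fix $t$ and $i\in\{t,t+1\}$, and condition on $U_i$ and $V$. If
$Y_i\notin\{0,2n\}$, then $\xi_t$ is $\eta_t$ times a sign determined by $U_i$, so
it has mean zero. Otherwise $\xi_t$ is determined by $Y_i$. Hence
$$|\E(\xi_t\mid Y_i+V)|\leq\PP\big(Y_i\in\{0,2n\}\mid Y_i+V\big).$$
The right side vanishes when $i$ is even, since $Y_i$ is then odd.

Let $i$ be odd. Then $Y_i$ takes each of the values $0$ and $2n$ with probability
$1/(2n)$, and each of $2,4,\dots,2n-2$ with probability $1/n$. For
$1\leq j\leq n$ we get
$$\PP(Y_i+V=2j-1)=\frac{2j-1}{2n^2},\qquad
\PP\big(Y_i\in\{0,2n\},\ Y_i+V=2j-1\big)=\frac1{2n^2}.$$
The remaining values of $Y_i+V$ are obtained from these by the symmetry
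$(Y_i,V)\mapsto(2n-Y_i,2n-V)$. Therefore
$$\E\Big[\,\E(\xi_t\mid Y_i+V)^2\Big]
\leq2\sum_{j=1}^n\frac{2j-1}{2n^2}\cdot\frac1{(2j-1)^2}
\leq\frac{1+\log n}{n^2},$$
and \eqref{nchoice} finishes the proof.
\end{proof}

\begin{definition}
For $z\in\Z^k$, the \textbf{cloud} $\mu_z$ is the law of the vertex
$(2z+Y+V,\,s)$. Here $Y$, $V$ and $s$ are independent, $Y$ and $V$ have the product
law $\alpha^k$, and $s$ is uniform in $S$. We write $\overline F(z)$ for the mean
of $F$ under $\mu_z$.
\end{definition}

\begin{proposition}\label{conc}
For every $z\in\Z^k$,
$$\sum_v\mu_z(v)\,\|F(v)-\overline F(z)\|\leq\frac{33\,nK}\lambda .$$
\end{proposition}
\begin{proof}
Take $k$ independent copies of the objects in Lemma \ref{walk}, one for each
coordinate, and use the same letters for the resulting vectors. Put
$x_t=2z+Y_t+V$. All coordinates of $x_t$ have the same parity, so $x_t\in\Lambda$.
Also $x_{t+1}=x_t+\xi_t$ with $\xi_t\in S$.

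Let $i\in\{t,t+1\}$. Given $x_i$, the coordinates of $\xi_t$ are independent, and
the law of each depends only on the corresponding coordinate of $x_i$. For a
random sign with mean $b$, twice the sum of the squares of its two probabilities
is $1+b^2$. By independence and Lemma \ref{walk},
$$\chi(\xi_t\mid x_i)\leq(1+1/k)^k\leq e .$$
So Proposition \ref{short} applies to each of the $2n$ steps. Summing, we find
that independent vectors $Y,Y',V$ of law $\alpha^k$ satisfy
$$\E\,\|a(2z+Y+V)-a(2z+Y'+V)\|\leq16\,nK/\lambda .$$
A second application replaces $V$ by an independent copy $V'$. Thus the positions
$x,x'$ of two independent samples from $\mu_z$ satisfy
$\E\|a(x)-a(x')\|\leq32\,nK/\lambda$.

Since $\overline F(z)=\E\,a(x')$, convexity gives
$\E\|a(x)-\overline F(z)\|\leq32\,nK/\lambda$. Finally,
$\E\|F(x,s)-a(x)\|\leq K/\lambda$ by Lemma \ref{fibre}.
\end{proof}
\noindent
The same choice of $n$ makes neighbouring clouds overlap.

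\begin{lemma}\label{overlap}
If $\|z-z'\|_\infty\leq1$, then $\sum_v\min(\mu_z(v),\mu_{z'}(v))\geq1/32$.
\end{lemma}
\begin{proof}
A coordinate of $(Y+V)/2$ has the law $w(i)=\max(0,\min(i,2n-i))/n^2$ on $\Z$. We
have
$$\sum_{i\in\Z}\big(\sqrt{w(i)}-\sqrt{w(i-1)}\big)^2
=\frac2{n^2}\sum_{j=1}^n\big(\sqrt j-\sqrt{j-1}\big)^2
\leq\frac{2(1+\log n)}{n^2}\leq\frac2k .$$
Hence $\sum_i\sqrt{w(i)w(i-1)}\geq1-1/k$. The clouds are product measures, so
$$\sum_v\sqrt{\mu_z(v)\mu_{z'}(v)}\geq(1-1/k)^k\geq1/4 .$$
By the Cauchy--Schwarz inequality, the square of the left side is at most
$\sum_v\min(\mu_z(v),\mu_{z'}(v))\cdot\sum_v\max(\mu_z(v),\mu_{z'}(v))$. The second
factor is at most $2$.
\end{proof}
\noindent
Say that a vertex is \textbf{near} a point $t\in\R^k$ if its position $x$
satisfies $\|x-2t\|_\infty\leq4n$. Put
\begin{equation}\label{Delta}
\Delta=\frac{2200\,nK}{\lambda}\leq\frac{8800\,K\sqrt{k\log k}}{\lambda}.
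\end{equation}

\begin{corollary}\label{smoothing}
There is a continuous map $\Phi:\R^k\to\ell^1(J)$ such that for every $t\in\R^k$
\begin{itemize}
\item $\Phi(t)$ is a convex combination of values of $F$ at vertices near $t$,
\item $\|\Phi(t)-F(v_t)\|\leq\Delta$ for some vertex $v_t$ near $t$.
\end{itemize}
\end{corollary}
\begin{proof}
Write $D=33\,nK/\lambda$, and let $\|z-z'\|_\infty\leq1$. Multiply the inequality
$$\|\overline F(z)-\overline F(z')\|\leq\|F(v)-\overline F(z)\|+\|F(v)-\overline F(z')\|$$
by $\min(\mu_z(v),\mu_{z'}(v))$ and sum over $v$. Proposition \ref{conc} and Lemma
\ref{overlap} give $\|\overline F(z)-\overline F(z')\|\leq64D$.

Take the standard triangulation of $\R^k$ with vertex set $\Z^k$, in which every
simplex lies in a unit cube. Let $\Phi$ be the extension of $\overline F$ that is
affine on simplices. Suppose that $t$ lies in a simplex having $z$ as a vertex.
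Every vertex in the support of $\mu_z$ has its position in $2z+[2,4n-2]^k$, so it
is near $t$. This proves the first claim.

Furthermore, $\|\Phi(t)-\overline F(z)\|\leq64D$. By Proposition \ref{conc}, some
$v_t$ in the support of $\mu_z$ satisfies $\|F(v_t)-\overline F(z)\|\leq D$. Since
$65D\leq\Delta$, the second claim follows.
\end{proof}

\section{Concentration implies that some edge crosses many walls}\label{walls}
\noindent
So far $F$ was an arbitrary Lipschitz map into $\ell^1$. Now we use discreteness,
together with the following classical result.
\vi
\textbf{Lebesgue covering theorem} (see \cite{HW})\textbf{.} \emph{If no member of
a finite open cover of a $k$-dimensional cube meets two opposite faces, then some
point lies in at least $k+1$ members.}

\begin{proposition}\label{hamming}
Let $F:X(k,B)\to\Ham(J)$ be $K$-Lipschitz, and let $\Delta$ be given by
\eqref{Delta}. If $3\Delta<k$, then there are vertices $v,v'$ at arbitrarily large
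distance such that $\|F(v)-F(v')\|<2k$.
\end{proposition}
\begin{proof}
Let $\Phi$ and $v_t$ be as in Corollary \ref{smoothing}. The function
$\psi(r)=\max(0,\min(1,3r-1))$ is $3$-Lipschitz and fixes $0$ and $1$. Apply it to
each coordinate of $\Phi$, and call the resulting map $\Psi$. Then
\begin{equation}\label{close}
\|\Psi(t)-F(v_t)\|\leq3\Delta .
\end{equation}
If $\Psi(t)_j\notin\{0,1\}$, then $1/3<\Phi(t)_j<2/3$, and so
$|\Phi(t)_j-F(v_t)_j|>1/3$. Hence at most $3\Delta<k$ coordinates of $\Psi(t)$
differ from $0$ and $1$.

Restrict $\Psi$ to the cube $[0,R]^k$. Only finitely many vertices are near a
point of this cube, and each value of $F$ has finite support. So $\Psi$ maps the
cube continuously into the $(k-1)$-skeleton $P$ of a finite-dimensional cube.

We claim that $\Psi(t)=\Psi(t')$ for some $t,t'$ on opposite faces of $[0,R]^k$.
Otherwise there is a $\delta>0$ such that the images of opposite faces are always
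at distance at least $\delta$. As $\dim P\leq k-1$, the polyhedron $P$ has a finite
open cover by sets of diameter less than $\delta$ in which each point is covered
at most $k$ times. The preimages of these sets contradict the Lebesgue covering
theorem.

For such $t,t'$, inequality \eqref{close} gives
$\|F(v_t)-F(v_{t'})\|\leq6\Delta<2k$. The distance between $v_t$ and $v_{t'}$ is at
least $2R-8n$, and $R$ was arbitrary.
\end{proof}

\begin{proposition}\label{atoms}
Let $F:X(k,B)\to\Prob(J)\subset\ell^1(J)$ be $K$-Lipschitz. Suppose that
\begin{itemize}
\item each $F(v)$ has at most $m$ atoms,
\item the sets $\{v:F(v)_j>0\}$, $j\in J$, have uniformly bounded diameter.
\end{itemize}
If $\Delta\leq1/2$, then $m>k/3$.
\end{proposition}
\begin{proof}
The probability measure $\Phi(t)$ gives mass at least $1/2$ to the support of
$F(v_t)$. So it has an atom of mass at least $1/(2m)$. Hence the open sets
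$$O_j=\{t\in\R^k:\Phi(t)_j>1/(3m)\}$$
cover $\R^k$, and each point lies in fewer than $3m$ of them. If $t\in O_j$, then
$F(v)_j>0$ for some $v$ near $t$. Thus the sets $O_j$ have uniformly bounded
diameter, and only finitely many of them meet a given cube. The Lebesgue covering
theorem, applied to a large cube, gives $k+1<3m$.
\end{proof}
\noindent
We now transfer these facts to other graphs.

\begin{definition}
A connected graph $G$ \textbf{contains a $(k,\lambda,L)$-copy} if for some
$\lambda$-expander $B$ on $\{-1,1\}^k$ there is an $L$-Lipschitz coarse embedding
$\iota:X(k,B)\to G$.
\end{definition}
\noindent
Only the Lipschitz constant of $\iota$ is prescribed. The rate at which
$d(\iota v,\iota w)$ tends to infinity may depend on $k$ in any way.

\begin{corollary}\label{transfer}
There is an absolute constant $c_0>0$ with the following property. Let $G$ be a
connected graph of bounded vertex degrees that contains a $(k,\lambda,L)$-copy,
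and put
$$\kappa=\frac{c_0\lambda}{L}\sqrt{\frac k{\log k}}\,.$$
\begin{enumerate}
\item Every coarse embedding of $G$ into a Hamming cube has Lipschitz constant at
least $\kappa$.
\item $m_G(N)\geq\kappa$ for all $N\geq k$.
\item $D_G(r)>k/3$ for all $r\geq L\sqrt k\,(\log k)^{3/2}/(c_0\lambda)$.
\end{enumerate}
\end{corollary}
\begin{proof}
We take $c_0=10^{-6}$. Let $F:G\to\Ham(J)$ be $K$-Lipschitz, and suppose that
$\|F(v)-F(w)\|\geq2k$ whenever $v$ and $w$ are sufficiently far apart. Then
$F\circ\iota$ is $KL$-Lipschitz and has the same separation property. By
Proposition \ref{hamming} and \eqref{Delta}, we have
$3\cdot8800\,KL\sqrt{k\log k}/\lambda\geq k$. Therefore
\begin{equation}\label{Kbound}
K\geq4\kappa .
\end{equation}
This proves (1).
\vi
For (2), let $Y_1,\dots,Y_N$ be separators such that each vertex lies in at most
$m$ of them. Let $P_i$ be the partition of $G$ into the components of
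$G\setminus Y_i$ and the singletons of $Y_i$. Write $P_i(v)$ for the class of $v$,
and define the $N$-element set
$$F(v)=\{(i,P_i(v)):1\leq i\leq N\}.$$
Adjacent vertices lie in different classes of $P_i$ only if one of them is in
$Y_i$. So $F$ is a $4m$-Lipschitz map into a Hamming cube. The classes have
uniformly bounded diameter, so sufficiently distant vertices have images at
distance $2N\geq2k$. Now \eqref{Kbound} gives $m\geq\kappa$.
\vi
For (3), suppose that $G$ is covered by $m\leq k/3$ families as in the definition
of $D_G(r)$. Let $J$ be the disjoint union of the families, and put
$\beta=2\log(m+1)/r$. For $U\in J$ define
$$\varphi(v)_U=\exp\big(\beta\max(0,\,r/2-d(v,U))\big)-1 .$$
In each family, at most one $U$ satisfies $d(v,U)<r/2$. So $\varphi(v)$ has at most
$m$ nonzero coordinates. Also $\|\varphi(v)\|\geq e^{\beta r/2}-1=m$, because $v$
lies in some $U$.

If $v$ and $w$ are adjacent, then
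$|\varphi(v)_U-\varphi(w)_U|\leq(e^\beta-1)(\varphi(v)_U+1)$. The left side is
nonzero for at most $2m$ sets $U$. Hence
$$\|\varphi(v)-\varphi(w)\|\leq(e^\beta-1)(\|\varphi(v)\|+2m)
\leq3(e^\beta-1)\|\varphi(v)\| .$$
It follows that $F(v)=\varphi(v)/\|\varphi(v)\|$ satisfies
$$\|F(v)-F(w)\|\leq\min\big(2,\,6(e^\beta-1)\big)\leq12\beta\leq\frac{24\log k}r .$$
The map $F\circ\iota$ meets the two conditions of Proposition \ref{atoms}. By
\eqref{Delta} and our assumption on $r$, its constant $\Delta$ is at most
$$\frac{8800\cdot24\,L\sqrt k\,(\log k)^{3/2}}{\lambda r}\leq 211200\,c_0<\frac12 .$$
So $m>k/3$, a contradiction.
\end{proof}

\section{Graphs of subexponential growth}\label{subexp}
\noindent
The goal of this section is to prove Theorem \ref{growth}. We use the standard
fact that for some $\lambda_0>0$ there are $3$-regular graphs of spectral gap at
least $\lambda_0$ on every sufficiently large even number of vertices. It follows
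from \cite{Bollobas} and the discrete Cheeger inequality. So for all $k\geq k_0$
there is a $3$-regular $\lambda_0$-expander $B_k$ on $\{-1,1\}^k$. The graph
$X_k=X(k,B_k)$ has degree five.
\vi
Given $\gamma>2/3$, choose $0<\beta<1/2$ with $1/(1+\beta)<\gamma$. Let $Z_k$ be
obtained from $X_k$ by replacing each edge with a path of length
$L_k=\lceil k^\beta\rceil$.

\begin{lemma}\label{balls}
There is a constant $C$, independent of $k$, such that every ball of radius
$r\geq1$ in $Z_k$ has at most $\exp(Cr^\gamma)$ vertices.
\end{lemma}
\begin{proof}
A ball of radius $\rho$ in $X_k$ has at most $6^\rho$ vertices, by the degree
bound. It also has at most $2^k(2\rho+1)^k$ vertices, since each step changes each
coordinate of the position by at most one.

Consider a ball of radius $r$ in $Z_k$. Every subdivided edge that meets it has an
endpoint in a fixed ball of radius $r/L_k+1$ in $X_k$, and contributes at most
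$2r+2$ vertices. So the logarithm of the size of our ball is at most
$$\log(10r+10)+\min\big((r/L_k+1)\log6,\ k\log(4r+6)\big).$$
If $r\leq k^{1+\beta}$, then $r/L_k\leq r^{1/(1+\beta)}$. Otherwise
$k\leq r^{1/(1+\beta)}$. In both cases the displayed quantity is
$O(r^{1/(1+\beta)}\log(r+1))$, uniformly in $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Take a ray with vertices $k_0,k_0+1,\dots$, and join its vertex $k$ by an edge to
one of the original vertices of $Z_k$. The resulting graph $G$ is connected, has
maximum degree six, and contains each $Z_k$ isometrically. A ball of radius $r$ in
$G$ meets at most $2r+1$ of the graphs $Z_k$. Each intersection lies in a ball of
radius $r$ of $Z_k$. So Lemma \ref{balls} gives the growth bound.

The graph $G$ contains a $(k,\lambda_0,L_k)$-copy for every $k\geq k_0$. The
corresponding constant $\kappa$ in Corollary \ref{transfer} is at least a fixed
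multiple of $k^{1/2-\beta}/\sqrt{\log k}$, which tends to infinity. By part (1),
$G$ has no coarse embedding into a Hamming cube, hence none into a median graph.
Part (2), with $k=N$, gives $m_G(N)\geq N^\eta$ for any $\eta<1/2-\beta$ and all
large $N$.
\end{proof}
\noindent
Graphs of uniformly subexponential growth have Property A \cite{Tu}. We do not
know whether the exponent $2/3$ is optimal.

\section{Solvable groups}\label{solvable}
\noindent
In this section we prove Theorem \ref{main}. First we realize direction graphs as
Cayley graphs. Regard $S=\{-1,1\}^k$ as a group under coordinatewise
multiplication. The next lemma is a case of the Alon--Roichman theorem \cite{AR}.

\begin{lemma}\label{code}
There are $c_1,\dots,c_{8k}\in S$ such that the Cayley multigraph $B$ of $S$ with
respect to these elements is a $\frac12$-expander.
\end{lemma}
\begin{proof}
The nontrivial eigenvalues of the random walk are the averages of the nontrivial
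characters of $S$ over $c_1,\dots,c_{8k}$. Choose the $c_i$ independently and
uniformly. By Hoeffding's inequality, a given average exceeds $1/2$ with
probability at most $e^{-k}$. There are fewer than $2^k$ nontrivial characters.
\end{proof}
\noindent
Let $H_k=\Lambda\rtimes S$ be the metabelian group with the product
$$(x,s)(y,t)=(x+sy,\ st),$$
where $sy$ and $st$ are coordinatewise products. Let $\one=(1,\dots,1)$. Right
multiplication by $(\one,\one)$ sends $(x,s)$ to $(x+s,s)$. Right multiplication by
$(0,c_i)$ sends $(x,s)$ to $(x,sc_i)$. So $X(k,B)$ is the Cayley graph of $H_k$
with respect to these $8k+1$ elements, which we call the \textbf{standard
generators}. The formula $\theta(x,s)=(-x,s)$ defines an automorphism of $H_k$ that
sends each standard generator to its inverse.
\vi
Let $H$ be the direct sum of the groups $H_k$ over $k=2,4,8,\dots$. List all their
standard generators as $h_1,h_2,\dots$, in order of increasing $k$. Those of $H_k$
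occur among the first $17k$ terms.

\begin{proposition}\label{embedding}
Let $Q$ be an infinite finitely generated solvable group of derived length $l$.
Let $q_1,q_2,\dots$ be its elements in order of nondecreasing word length. Then
there is a finitely generated solvable group $\Gamma$ of derived length at most
$l+3$ whose Cayley graph contains a $(k,\frac12,4|q_{17k}|+4)$-copy for each
$k=2,4,8,\dots$.
\end{proposition}
\begin{proof}
Let $P=(H\times H)\rtimes\langle\omega\rangle$, where the involution $\omega$
exchanges the two factors. Let $W=P^Q\rtimes Q$ be the unrestricted wreath product,
with $(qgq^{-1})(p)=g(q^{-1}p)$ for $g\in P^Q$ and $p,q\in Q$. Since $H$ is
metabelian, $P$ has derived length at most $3$, and $W$ has derived length at most
$l+3$. Define $f,\delta\in P^Q$ by
\begin{itemize}
\item $f(q_i)=(h_i,1)$ for all $i\geq1$,
\item $\delta(1)=\omega$, and $\delta(q)=1$ for $q\neq1$.
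\end{itemize}
Let $\Gamma\leq W$ be generated by $f$, $\delta$ and the generators of $Q$.

The function $f_i=q_i^{-1}fq_i$ takes the value $(h_i,1)$ at the identity of $Q$.
Hence $f_i\delta f_i^{-1}\delta$ is trivial away from the identity, and its value
there is
$$(h_i,1)\,\omega\,(h_i^{-1},1)\,\omega=(h_i,h_i^{-1}).$$
This element has word length at most $4|q_i|+4$ in $\Gamma$.

For $h\in H_k$, let $\iota(h)\in P^Q$ take the value $(h,\theta(h))$ at the
identity and be trivial elsewhere. Then $\iota:H_k\to W$ is an injective
homomorphism. If $h_i$ is a standard generator of $H_k$, then
$\theta(h_i)=h_i^{-1}$, so $\iota(h_i)=f_i\delta f_i^{-1}\delta$. Thus $\iota$ maps
$H_k$ into $\Gamma$ and is $(4|q_{17k}|+4)$-Lipschitz. Finally, an injective
homomorphism between finitely generated groups is a coarse embedding, because
balls in the target are finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
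Apply Proposition \ref{embedding} to the lamplighter group $Q=(\Z/2\Z)\wr\Z$. It is
metabelian and has exponential growth, so $|q_i|=O(\log i)$. We obtain a group
$\Gamma$ of derived length at most five. For some constant $C$, its Cayley graph
$G$ contains a $(k,\frac12,C\log k)$-copy whenever $k\geq2$ is a power of two. The
constant $\kappa$ of Corollary \ref{transfer} is then a fixed multiple of
$\sqrt k/(\log k)^{3/2}$.
\vi
(1) Since $\kappa$ is unbounded, $G$ has no coarse embedding into a Hamming cube,
hence none into a median graph. Integer vectors satisfy
$\|x\|_p\leq\|x\|_1\leq\|x\|_p^p$. So a coarse embedding of $G$ into the integer
lattice of $\ell^p$ would also be one into the integer lattice of $\ell^1$. That
lattice embeds isometrically into a Hamming cube: replace each coordinate by the
set of unit intervals between it and $0$.
\vi
(2) Use Corollary \ref{transfer}(2) with the power of two satisfying
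$N/2<k\leq N$.
\vi
(3) By Corollary \ref{transfer}(3), there is a constant $C'$ such that
$D_G(r)>k/3$ whenever $k\geq2$ is a power of two and
$C'\sqrt k\,(\log k)^{5/2}\leq r$. For large $r$, the largest such $k$ is at least
a fixed multiple of $r^2/(\log r)^5$. The remaining bounded range of $r$ is covered
by decreasing $c$.
\end{proof}
\noindent
If we take $Q=\Z^3$ instead, then $|q_i|=O(i^{1/3})$ and the derived length is at
most four. Now $\kappa$ is at least a fixed multiple of $k^{1/6}/\sqrt{\log k}$.
So this group also satisfies (1) and is not boundedly hyperfinite.

\section{Free actions}\label{actions}
\noindent
Let $\Gamma$ be the group of Theorem \ref{main}. Since it is amenable, the graph of
any of its free Borel actions is uniformly amenable. By \cite[Section 10]{Elek},
its free actions of bounded type are uniformly hyperfinite. In particular, this
holds for its free probability measure preserving actions. We conclude by showing
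that in none of these actions can the fractional separators be rounded with bounded
loss.

\begin{proposition}\label{free}
Let $\cG$ be the graph of a free Borel action of $\Gamma$ on a standard Borel space
$X$, and let $\mu$ be a quasi-invariant probability measure. Let $N\geq2$, and let
$Y_1,\dots,Y_N$ be Borel separators of $\cG$. Then the set
$$A=\Big\{x\in X:\ |\{i:x\in Y_i\}|\geq\frac{c\sqrt N}{(\log N)^{3/2}}\Big\}$$
meets every orbit and has positive measure.
\end{proposition}
\begin{proof}
By freeness, the graph induced on an orbit is isomorphic to the Cayley graph of
$\Gamma$. The sets $Y_i$ restrict to separators of this graph, so $A$ meets the
orbit by Theorem \ref{main}(2). Thus countably many translates of $A$ cover $X$.
Quasi-invariance gives $\mu(A)>0$.
\end{proof}

\begin{corollary}
For a free action of $\Gamma$, the following hold.
\begin{itemize}
\item If $N\geq2$ Borel separators contain almost every point at most $\eps N$
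times, then $N(\log N)^3\geq c^2\eps^{-2}$.
\item For any infinite sequence of Borel separators, the number of terms containing
a point is not essentially bounded.
\end{itemize}
\end{corollary}
\noindent
The first statement is a lower bound for the number of separators in Theorem
\ref{ETtheorem}. The second leaves two possibilities for a proof of Conjecture
\ref{conj} along the lines of Lemma \ref{pointfinite}. One may allow each point to
lie in a finite but unbounded number of separators. Or one may cut the graph into
finite pieces whose sizes are not bounded. For the group $\Gamma$, at least one of
these relaxations is unavoidable.

\end{document}
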